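\documentclass[a4paper]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\begin{document}

\title{Triple linking numbers and the undecidability of smooth H-sliceness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct a compact simply connected smooth 4--manifold $W$ for
  which no algorithm decides whether a link in $S^3$ is smoothly
  H-slice in $W$, that is, bounds disjoint smooth disks which are
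  null-homologous relative to the boundary.  The number of components
  can be fixed in advance.  The result also holds for locally flat
  disks, and persists under connected sum with any closed 4--manifold.
  We obtain a similar result in a closed connected sum of copies of
  $S^2\times S^2$, for disks whose homology classes satisfy a fixed
  system of linear equations.  The proof reduces Hilbert's tenth
  problem to an equation between triple linking forms, and realizes
  each solution by smooth disks using a number of stabilizations that
  does not depend on the solution.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a compact connected oriented 4--manifold, and let $W^\circ$
be the complement of an open ball in its interior.  We identify the new
boundary component with $S^3$.  An oriented link $L\subset S^3$ is
\emph{smoothly H-slice in $W$} if its components bound disjoint smooth
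properly embedded disks in $W^\circ$, each representing zero in
$H_2(W^\circ,\partial W^\circ)$.  With locally flat disks instead, $L$
is \emph{topologically H-slice}.  For $W=S^4$ these are the classical
notions of a slice link.  For other closed 4--manifolds, H-sliceness is
sensitive enough to detect exotic smooth structures~\cite{MMP}.

Whether sliceness can be decided by an algorithm is a well known open
problem; see for instance~\cite{Manolescu}.  De Mesmay, Rieck, Sedgwick
and Tancer proved that computing the smooth 4--ball Euler characteristic
of a link is NP-hard~\cite{MRST}.  The classical undecidability results
in dimension four go back to Markov (see~\cite{FHK}), and their source
is the fundamental group of the manifold.  To our knowledge, the
decision problem for smooth H-sliceness has not been settled in any
compact simply connected 4--manifold.  We show that it can be
unsolvable.

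\begin{theorem}\label{thm:main}
  There are a compact simply connected smooth 4--manifold $W$ and an
  integer $m$ such that no algorithm decides, given a diagram of an
  $m$--component link in $S^3$, whether the link is smoothly H-slice
  in~$W$.  The same holds for topological H-sliceness, and with $W$
  replaced by $W\#X$ for any closed oriented smooth 4--manifold~$X$.
\end{theorem}

For a link $\Lambda$, let $X_\Lambda$ be the 4--manifold obtained from
$B^4$ by attaching zero-framed 2--handles along~$\Lambda$.
Theorem~\ref{thm:main} follows by applying the next statement to a
recursively enumerable set which is not recursive.

\begin{theorem}\label{thm:precise}
  Let $S\subset\N$ be recursively enumerable.  There are a link
  $\Lambda$, integers $b$ and $m$, and a computable sequence of
  $m$--component links $L_n$ with the following properties:
  \begin{enumerate}
  \item If $n\in S$, then $L_n$ is smoothly H-slice in
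    $X_\Lambda\#\,b(S^2\times S^2)$.
  \item If $n\notin S$, then $L_n$ is not topologically H-slice in
    $X_\Lambda\#X$ for any closed oriented 4--manifold~$X$.
  \end{enumerate}
\end{theorem}

The closest earlier work concerns stabilizations of~$S^4$.  By a theorem
of Schneiderman~\cite{Schneiderman}, a link is H-slice in some connected
sum of copies of $S^2\times S^2$ if and only if its linking numbers,
triple linking numbers, mod~2 Sato--Levine invariants and the Arf
invariants of its components vanish.  The number of summands needed was
studied by Conway and Nagel~\cite{CN}.  In particular, stable
H-sliceness in $S^4$ is decidable.  Theorem~\ref{thm:precise} shows that
no such criterion exists for simply connected 4--manifolds in general.

\begin{corollary}\label{cor:stable}
  There is a link $\Lambda$ such that no algorithm decides whether a
  given link is H-slice in $X_\Lambda\#\,k(S^2\times S^2)$ for some~$k$,
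  in either category.
\end{corollary}

The manifold $W$ of Theorem~\ref{thm:main} has nonempty boundary.  There
is also a version in a closed manifold $X$, where we identify
$H_2(X^\circ,\partial X^\circ)$ with~$H_2(X)$.

\begin{theorem}\label{thm:closed}
  There are a connected sum $X$ of copies of $S^2\times S^2$, classes
  $e_1,\ldots,e_r\in H_2(X)$ and an integer $m$ for which the following
  problem is undecidable, in either category: given a link with $r+m$
  components, does it bound disjoint disks
  $\Delta_1,\ldots,\Delta_{r+m}$ in $X^\circ$ with $[\Delta_i]=e_i$ for
  $i\le r$ and $[\Delta_i]\in\Z e_1+\cdots+\Z e_r$ for $i>r$?
\end{theorem}

These results leave the classical case $W=S^4$ open.  Our method also
needs links with many components, and it needs the condition on the
homology classes of the disks.

The obstruction in Theorem~\ref{thm:precise}(2) comes from Milnor's
triple linking numbers~\cite{Milnor}, whose role in 4--manifolds with
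boundary goes back to Matsumoto~\cite{Matsumoto}.  If $L$ is H-slice in
$X_\Lambda\#X$, then an integer matrix carries the triple linking form
of $\Lambda$ to that of~$L$.  We choose the forms so that such a matrix
amounts to a solution of a given Diophantine equation.  The idea of
encoding Hilbert's tenth problem by commutators or alternating forms
appears in work of Roman'kov on nilpotent groups~\cite{Romankov} and of
\v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'{\i}nek and Wagner on
extensions of maps~\cite{CKMVW}.

For Theorem~\ref{thm:precise}(1), the difficulty is that the size of a
solution has no computable bound, whereas the 4--manifold must be fixed.
We arrange that each elementary equation is represented by one punctured
torus.  A solution selects a simple closed curve on that torus, and a
single stabilization compresses the curve, however complicated it is.

In Section~\ref{sec:obstruction} we prove the obstruction, and in
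Section~\ref{sec:compression} we describe the compression.
Section~\ref{sec:algebra} contains the algebraic part of the reduction.
Theorem~\ref{thm:precise} is proved in Section~\ref{sec:links} and
Theorem~\ref{thm:closed} in Section~\ref{sec:closed}.

\section{Triple linking numbers and null-homologous disks}
\label{sec:obstruction}

Links are ordered and oriented, and homology has integer coefficients.
A link is \emph{algebraically split} if all its pairwise linking numbers
vanish.  For such a link $L$, let $M_L$ be the zero surgery manifold and
let $H_L=H_1(S^3-L)=H_1(M_L)$.  This group is free abelian on the
meridians $m_i$.  The \emph{triple linking form} of $L$ is
\[
\mu(L)=\sum_{i<j<k}\bar\mu_L(ijk)\,m_i\wedge m_j\wedge m_k
\in\ext{3}H_L,
\]
where $\bar\mu_L(ijk)$ is Milnor's invariant.  By Turaev~\cite{Turaev},
for $u,v,w\in H^1(M_L)=\Hom(H_L,\Z)$ we have
\begin{equation}\label{eq:cup}
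  \langle u\cup v\cup w,[M_L]\rangle
  =\pm\langle u\wedge v\wedge w,\mu(L)\rangle,
\end{equation}
with a sign depending only on conventions.  For a homomorphism $\phi$,
we write $\phi_*$ for the induced map on third exterior powers.  Since
$(-\phi)_*=-\phi_*$, orientation conventions will not affect our
statements.

Let $W$ be a compact oriented 4--manifold.  Suppose an algebraically
split link $L$ bounds disjoint locally flat disks $\Delta_j$
in~$W^\circ$.  Capping $\Delta_j$ with a Seifert surface gives a class
$\sigma_j\in H_2(W^\circ)$.  Locally flat disks have normal bundles
\cite[Section~9.3]{FQ}, so their exterior $Y$ is a compact manifold.  If
$\sigma_j\cdot\sigma_j=0$ for all $j$, then the disks induce the zero
framing, and $\partial Y$ is the disjoint union of $M_L$
and~$\partial W$.

\begin{lemma}\label{lem:extend}
  In this situation, a class $u\in H^1(M_L)$ extends over $Y$ if and
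  only if $\sum_j u(m_j)[\Delta_j]=0$ in
  $H_2(W^\circ,\partial W^\circ)$.
\end{lemma}

\begin{proof}
  Consider the exact sequence
  \[
  H^1(Y)\longrightarrow H^2(W^\circ,Y)\longrightarrow H^2(W^\circ).
  \]
  The middle group is free abelian on the Thom classes of the disks.  In
  this basis the first map is evaluation on the meridians.  The second
  map sends the Thom class of $\Delta_j$ to the Poincar\'e dual
  of~$[\Delta_j]$.  A class in $H^1(M_L)$ is determined by its values on
  the meridians, so the lemma follows.
\end{proof}

\begin{proposition}\label{prop:obstruction}
  Let $\Lambda$ and $L$ be algebraically split links and let $X$ be a
  closed oriented 4--manifold.  If $L$ is topologically H-slice in
  $X_\Lambda\#X$, then there is a homomorphism
  $\phi\colon H_\Lambda\to H_L$ with $\phi_*\mu(\Lambda)=\mu(L)$.
\end{proposition}

\begin{proof}
  Let $W=X_\Lambda\#X$.  Each $\sigma_j$ maps to $[\Delta_j]=0$ in
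  $H_2(W^\circ,\partial W^\circ)$, so it has square zero.  Thus the
  exterior $Y$ is an oriented cobordism between $M_L$ and~$M_\Lambda$.
  By Lemma~\ref{lem:extend}, the restriction $H^1(Y)\to H^1(M_L)$ is
  onto.  Choose a section and compose it with restriction to $M_\Lambda$
  to obtain a homomorphism $\psi\colon H^1(M_L)\to H^1(M_\Lambda)$.  A
  product of three classes in $H^1(Y)$ vanishes on $[\partial Y]$, so
  $\psi$ preserves triple cup products up to an overall sign.
  By~\eqref{eq:cup}, we may take $\phi$ to be the dual of $\psi$ or
  of~$-\psi$.
\end{proof}

\section{Attaching and compressing punctured tori}
\label{sec:compression}

\begin{definition}
  A \emph{punctured torus attached to a component $K$} of a link $L$ is
  a compact orientable surface $G\subset S^3$ of genus one with
  connected boundary, such that $G\cap L$ is an arc contained in both
  $K$ and~$\partial G$.  We denote by $L[G]$ the link obtained by
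  replacing this arc with the rest of~$\partial G$.  For disjoint
  punctured tori $G_1,\ldots,G_b$, the link $L[G_1,\ldots,G_b]$ is
  defined similarly.
\end{definition}

We identify $H_{L[G]}$ with $H_L$ by matching meridians.  A
\emph{basis} of $G$ is a pair of oriented simple closed curves in its
interior which meet transversely once.

\begin{lemma}\label{lem:attach}
  Let $L$ be algebraically split, and let $G$ be attached to a component
  $K$ with meridian~$g$.  Suppose a basis of $G$ represents
  $\alpha,\beta\in H_L$.  Then $L[G]$ is algebraically split and
  \[
  \mu(L[G])=\mu(L)\pm g\wedge\alpha\wedge\beta.
  \]
  Any $\alpha$ and $\beta$, and either sign, can be realized by some $G$
  whose basis curves have zero self-linking in the surface framing.
\end{lemma}

\begin{proof}
  Since $G$ misses the other components, the linking numbers are
  unchanged.  So are the triple linking numbers not involving~$K$.  For
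  two other components $K_j$ and $K_k$, let
  $\pi=\pi_1(S^3-(K_j\cup K_k))$, with lower central subgroups
  $\gamma_i\pi$.  As $\lk(K_j,K_k)=0$, the group
  $\gamma_2\pi/\gamma_3\pi$ is infinite cyclic, generated by
  $[m_j,m_k]$.  The triple linking number of $K_j$, $K_k$ and $K$ is the
  class of $K$ in this group.  Passing to $L[G]$ adds the class of
  $\partial G$, which is the commutator of the basis curves or its
  inverse.  This gives the formula.

  To construct $G$, join meridians by arcs to form two curves in the
  classes $\alpha$ and $\beta$ which meet at one point.  Plumb
  zero-framed annuli along them, and join the result to $K$ by a band.
  A half twist in this band changes the sign in the formula.
\end{proof}

Starting with an unlink, Lemma~\ref{lem:attach} shows that every element
of $\ext{3}\Z^m$ is the triple linking form of an algebraically split
link.  This is Sullivan's realization theorem~\cite{Sullivan}, expressed
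in terms of links.

Surgery on curves in a spanning surface is a standard way to produce
disks after stabilization; compare~\cite{CN}.  We need the following
form of it.

\begin{proposition}\label{prop:compress}
  Let $G_1,\ldots,G_b$ be disjoint punctured tori attached to a
  link~$L$.  Suppose the interior of each $G_i$ contains a nonseparating
  simple closed curve $v_i$ such that
  \begin{enumerate}
  \item $v_i$ has linking number zero with every component of $L$, and
  \item the self-linking of $v_i$ in the surface framing is even.
  \end{enumerate}
  Then $L\times 0$ and $L[G_1,\ldots,G_b]\times 1$ cobound disjoint
  smooth annuli in
  \[
  Z=(S^3\times[0,1])\#\,b(S^2\times S^2),
  \]
  each having intersection number zero with every class in~$H_2(Z)$.
\end{proposition}

\begin{proof}
  Write $L'=L[G_1,\ldots,G_b]$.  After rounding corners,
  \[
  F=\bigl(L\times[0,\tfrac12]\bigr)\cup
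  \Bigl(\bigcup_i G_i\times\tfrac12\Bigr)\cup
  \bigl(L'\times[\tfrac12,1]\bigr)
  \]
  is a smooth cobordism from $L$ to $L'$.  It consists of annuli with
  one handle added for each~$G_i$.  Frame the circle
  $v_i\times\frac12$ by its normal in $G_i$, the normal to $G_i$ in
  $S^3$, and the $[0,1]$ direction.  This gives a tubular neighborhood
  $S^1\times D^3$ which meets $F$ in $S^1\times D^1$.  For each $i$,
  replace the pair $(S^1\times D^3,S^1\times D^1)$ with
  $(D^2\times S^2,D^2\times S^0)$.  We obtain a 4--manifold $Z'$
  containing disjoint smooth annuli from $L$ to~$L'$.

  The surgery circles are null-homotopic.  Hence $Z'$ is diffeomorphic,
  relative to the boundary, to a connected sum of $S^3\times[0,1]$ with
  $b$ sphere bundles over $S^2$ \cite[Section~5.2]{GS}.  Let $B_i$ be
  the sphere $0\times S^2$ in the $i$th copy of $D^2\times S^2$.  Let
  $*\in S^2$ be the point corresponding to the downward direction in
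  $[0,1]$.  Define a closed surface $C_i$ as the union of $D^2\times *$,
  the vertical annulus from its boundary down to $v_i\times\frac14$, and
  a Seifert surface for $v_i$ in $S^3\times\frac14$.  Then
  $B_i\cdot B_j=0$ and $B_i\cdot C_j=\pm\delta_{ij}$, so these $2b$
  surfaces form a basis of~$H_2(Z')$.  Up to sign, $C_i\cdot C_i$ is the
  self-linking of~$v_i$.  By~(2) the intersection form is even, so all
  the sphere bundles are trivial and $Z'\cong Z$.

  The sphere $B_i$ meets just one annulus, in two points of opposite
  sign.  The surface $C_i$ meets the annuli only in $S^3\times\frac14$,
  where the intersection numbers are the linking numbers of $v_i$ with
  the components of~$L$.  These vanish by~(1).
\end{proof}

\section{Trivectors and Diophantine equations}
\label{sec:algebra}

\subsection{Rigid trivectors}

The homomorphism $\phi$ in Proposition~\ref{prop:obstruction} is not
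known in advance.  The following lemma will force it to fix a prescribed
set of meridians.

\begin{lemma}\label{lem:rigid}
  Let $s$ be a positive integer.  For all sufficiently large $m$ there
  is an element $\rho\in\ext{3}\Z^m$ with the following property.  If
  $\phi$ is an endomorphism of $\R^m$ and $\phi_*\rho-\rho\in\ext{3}P$
  for some subspace $P$ of dimension at most $s$, then $\phi=\id$.
\end{lemma}

\begin{proof}
  Assume $m\ge\max\{s,15\}$.  We show that the elements of
  $\ext{3}\R^m$ without this property form a semialgebraic set of
  positive codimension.  Such a set lies in a proper algebraic subset,
  and therefore misses some integer point.

  Let $\mathcal E$ be the union of the spaces $\ext{3}P$ with
  $\dim P\le s$.  It is semialgebraic of dimension at most $sm+s^3$.  If
  $\phi$ is a scalar $\lambda\ne1$ and $\phi_*\rho-\rho\in\mathcal E$,
  then $\rho\in\mathcal E$, since $\lambda^3\ne1$.  For large $m$ the
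  set $\mathcal E$ has positive codimension, so it remains to consider
  nonscalar~$\phi$.

  Let $j=j(\phi)$ be the largest integer for which there are vectors
  $v_1,\ldots,v_j$ such that
  \[
  v_1,\ldots,v_j,\ \phi v_1,\ldots,\phi v_j
  \]
  are linearly independent.  Then $j\ge1$.  Put
  $k=k(\phi)=\min\{j,\lfloor m/4\rfloor\}$.  We make two estimates.

  First, the endomorphisms with a given value of $k$ form a
  semialgebraic set of dimension at most~$5km$.  If
  $k=\lfloor m/4\rfloor$, this holds because $m^2\le5km$.  Otherwise
  $j=k$.  Let $Q$ be the span of the $2k$ vectors above, and let
  $\pi\colon\R^m\to\R^m/Q$ be the projection.  By maximality,
  $\pi\phi v$ is a multiple of $\pi v$ whenever $v\notin Q$.  Since
  $\dim\R^m/Q\ge2$, comparing $v$, $w$ and $v+w$ for independent $\pi v$
  and $\pi w$ shows that the multiple is a constant~$\lambda$.  Thus
  $\phi-\lambda\,\id$ has image in $Q$, and has rank at most~$2k$.  Such
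  endomorphisms form a set of dimension at most $4km+1\le 5km$.

  Second, the endomorphism $\phi_*-\id$ of $\ext{3}\R^m$ has rank at
  least $km^2/10$.  To see this, choose a complement $C$ to the span of
  $v_1,\ldots,v_k,\phi v_1,\ldots,\phi v_k$.  For
  $\eta_1,\ldots,\eta_k\in\ext{2}C$ we have
  \[
  (\phi_*-\id)\Bigl(\sum_{i\le k}v_i\wedge\eta_i\Bigr)
  \equiv-\sum_{i\le k}v_i\wedge\eta_i
  \]
  modulo the ideal generated by $\phi v_1,\ldots,\phi v_k$.  The right
  side is nonzero modulo this ideal unless all $\eta_i$ vanish.  So the
  rank is at least $k\binom{m-2k}{2}\ge km^2/10$.

  For fixed $\phi$ and $\epsilon\in\mathcal E$, the solutions $\rho$ of
  $\phi_*\rho-\rho=\epsilon$ therefore form an affine subspace of
  codimension at least $km^2/10$, or the empty set.  As $\phi$ and
  $\epsilon$ vary with $k$ fixed, these subspaces sweep out a
  semialgebraic set of codimension at least
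  \[
  km^2/10-5km-sm-s^3.
  \]
  For large $m$ this is positive for every $k\ge1$.  There are finitely
  many values of $k$, so the lemma follows.
\end{proof}

\subsection{Encoding a recursively enumerable set}
\label{subsec:encoding}

Fix a recursively enumerable set $S\subset\N$.  By the theorem of Davis,
Putnam, Robinson and Matiyasevich~\cite{Matiyasevich}, together with the
four squares theorem, there is an integer polynomial $f$ such that a
natural number $n$ lies in $S$ if and only if $f(n,y_1,\ldots,y_l)=0$
has an integer solution.  Write this equation as an equality of two
nonzero polynomials with nonnegative coefficients, and introduce a
variable for each subexpression.  We obtain a finite system
$\mathcal P$ in variables $x_0,\ldots,x_d$, with equations of the forms
\[
x_i=1,\qquad x_i+x_j=x_k,\qquad x_ix_j=x_k,
\]
such that $n\in S$ if and only if $\mathcal P$ has an integer solution
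with $x_0=n$.

Let $E$ be the free abelian group on symbols
$t,z,p_0,\ldots,p_d,q_0,\ldots,q_d$.  Form the following list of pairs
of elements of~$E$:
\[
\begin{array}{ll}
  (t,\,p_j),\quad (z,\,q_j),\quad (t+z,\,p_j+q_j)
    & \text{for each variable } x_j,\\[2pt]
  (t,\,q_i-z) & \text{for each equation } x_i=1,\\[2pt]
  (t,\,q_i+q_j-q_k) & \text{for each equation } x_i+x_j=x_k,\\[2pt]
  (t+q_i,\,p_j+q_k) & \text{for each equation } x_ix_j=x_k.
\end{array}
\]
Denote these pairs by $(\alpha_1,\beta_1),\ldots,(\alpha_b,\beta_b)$.

\begin{lemma}\label{lem:pairs}
  Let $A$ be a free abelian group with a basis containing $t$ and $z$,
  and let $\phi\colon E\to A$ be a homomorphism fixing $t$ and~$z$.  The
  following are equivalent:
  \begin{enumerate}
  \item $\phi\alpha_i\wedge\phi\beta_i=0$ for all~$i$.
  \item There is an integer solution $x$ of $\mathcal P$ with
    $\phi p_j=x_jt$ and $\phi q_j=x_jz$ for all~$j$.
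  \end{enumerate}
  When these hold, $\phi\beta_i=c_i\,\phi\alpha_i$ for some
  integers~$c_i$.
\end{lemma}

\begin{proof}
  For the first two pairs attached to $x_j$, condition (1) says that
  $\phi p_j=x_jt$ and $\phi q_j=x_j'z$ for some integers $x_j$
  and~$x_j'$.  For the third it says that $x_j=x_j'$.  The wedge
  products of the three remaining types of pairs are then $t\wedge z$
  multiplied by $x_i-1$, by $x_i+x_j-x_k$ and by $x_k-x_ix_j$,
  respectively.  This proves the equivalence.  The required multiplier
  is $x_j$ in the first and last rows of the list, and $0$ in the other
  two.
\end{proof}

Put $s=2d+b+8$.  Choose $m\ge b+3$ and $\rho\in\ext{3}\Z^m$ as in
Lemma~\ref{lem:rigid}.  Write $H=\Z^m$, and give $b+3$ of its standard
basis elements the names $t,z,g_0,\ldots,g_b$.  Let $V$ be the direct
sum of $H$ with the free abelian group on the $p_j$ and $q_j$, so that
$E\subset V$.  Define
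\[
\nu=g_0\wedge t\wedge q_0+2\sum_{i=1}^b g_i\wedge\alpha_i\wedge\beta_i
\in\ext{3}V.
\]
The factor $2$ will provide the parity condition in
Proposition~\ref{prop:compress}.

\begin{proposition}\label{prop:algebra}
  Let $n\in\N$.  If a homomorphism $\phi\colon V\to H$ satisfies
  \[
  \phi_*(\rho+\nu)=\rho+n\,g_0\wedge t\wedge z,
  \]
  then $n\in S$.
\end{proposition}

\begin{proof}
  We have $\phi_*\rho-\rho=n\,g_0\wedge t\wedge z-\phi_*\nu$.  This lies
  in $\ext{3}P$, where $P$ is the real span of $\phi(E)$,
  $\phi g_0,\ldots,\phi g_b$, $g_0$, $t$ and~$z$.  Since
  \[
  \dim P\le(2d+4)+(b+1)+3=s,
  \]
  Lemma~\ref{lem:rigid} shows that $\phi$ is the identity on~$H$.
  Therefore
  \[
  g_0\wedge t\wedge(\phi q_0-nz)
  +2\sum_{i=1}^b g_i\wedge\phi\alpha_i\wedge\phi\beta_i=0.
  \]
  Let $A\subset H$ be spanned by the basis elements other than
  $g_0,\ldots,g_b$, and let $\bar\phi$ be $\phi$ followed by the
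  projection onto~$A$.  Collect the terms of the last equation which
  contain exactly one of the~$g_i$.  We obtain
  \[
  t\wedge(\bar\phi q_0-nz)=0
  \qquad\text{and}\qquad
  \bar\phi\alpha_i\wedge\bar\phi\beta_i=0\quad(1\le i\le b).
  \]
  By Lemma~\ref{lem:pairs}, $\mathcal P$ has an integer solution with
  $\bar\phi q_0=x_0z$.  The first equation gives $x_0=n$.
\end{proof}

\section{Links associated with a recursively enumerable set}
\label{sec:links}

We keep the notation of Section~\ref{subsec:encoding}, and use the same
symbol for a component of a link and for its meridian.

\subsection{The link $\Lambda$}

Choose an algebraically split $m$--component link $J$ with $H_J=H$ and
$\mu(J)=\rho$.  Let $U$ be an unlink split from $J$, with components
$p_0,\ldots,p_d,q_0,\ldots,q_d$.  Then $H_{J\cup U}=V$ and
$\mu(J\cup U)=\rho$.  Choose disjoint spanning disks for $U$ which
miss~$J$.  Choose disjoint arcs joining each $p_j$ to $t$ and each $q_j$
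to $z$, with interiors missing $J$ and the disks.  We call them the
\emph{guiding arcs}.

By Lemma~\ref{lem:attach}, we can attach disjoint punctured tori
$G_0,\ldots,G_b$ to the components $g_0,\ldots,g_b$ of $J\cup U$ so that
the following hold:
\begin{enumerate}
\item[(G1)] The basis of $G_0$ represents $(t,q_0)$.  For $i\ge1$, the
  basis $(a_i,a_i')$ of $G_i$ represents $(\alpha_i,2\beta_i)$.
\item[(G2)] All basis curves have zero self-linking, and the sign in
  Lemma~\ref{lem:attach} is positive for every~$G_i$.
\item[(G3)] Every $G_i$ misses the guiding arcs, and $G_0$ misses the
  spanning disks of all components of $U$ other than~$q_0$.
\end{enumerate}
For (G3), note that the complement of the arcs, the disks to be avoided
and the previously chosen surfaces is connected and contains the
required meridians.

Define $\Lambda=(J\cup U)[G_0,\ldots,G_b]$.  Since the $G_i$ are
disjoint, modifying the link along one of them does not change its
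linking numbers with curves on the others.  Hence $\Lambda$ is
algebraically split, and
\begin{equation}\label{eq:Lambda}
  \mu(\Lambda)=\rho+\nu.
\end{equation}

\subsection{The links $L_n$}

Let $x=(x_0,\ldots,x_d)\in\Z^{d+1}$.  Replace each of $p_j$ and $q_j$ by
$|x_j|$ zero-framed parallel copies, reversing their orientations if
$x_j<0$.  Band all copies of $p_j$ to $t$ and all copies of $q_j$ to
$z$, using disjoint orientation-compatible bands which run alongside the
guiding arcs.  The copies bound parallel spanning disks, and we choose
the bands to miss the interiors of these disks.  Call the resulting
$m$--component link $J(x)$.  We take the copies and bands so close to
$U$ and the guiding arcs that they miss the~$G_i$.

Retracting the disks and bands shows that $J(x)$ is isotopic to~$J$.
This isotopy need not avoid the~$G_i$.  Indeed, a curve in the interior
of $G_i$ representing $w\in V$ represents $\phi_x(w)$ in $H_{J(x)}=H$,
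where $\phi_x\colon V\to H$ is given by
\[
\phi_x|_H=\id,\qquad \phi_x(p_j)=x_jt,\qquad \phi_x(q_j)=x_jz.
\]
Define
\[
L_n=J(n,0,\ldots,0)[G_0].
\]
A diagram of $L_n$ is obtained from a fixed diagram by taking $n$
parallel copies of certain circles and bands, so the sequence $L_n$ is
computable.  By Lemma~\ref{lem:attach}, $L_n$ is algebraically split and
\begin{equation}\label{eq:Ln}
  \mu(L_n)=\rho+n\,g_0\wedge t\wedge z.
\end{equation}
By (G3), all the disks and bands other than those belonging to $q_0$ can
be retracted in the complement of~$G_0$.  Thus $J(x)[G_0]$ is isotopic
to $L_n$ whenever $x_0=n$.

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
  (1) Suppose $n\in S$, and let $x$ be a solution of $\mathcal P$ with
  $x_0=n$.  Identify $L_n$ with $J(x)[G_0]$, and put
  \[
  L'=J(x)[G_0,G_1,\ldots,G_b].
  \]
  The link $L'$ is obtained from zero-framed parallel copies of
  components of $\Lambda$ by band sums, each of which joins two distinct
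  components.  It therefore bounds disjoint smooth disks in
  $X_\Lambda^\circ$, formed from the bands and parallel copies of the
  cores of the 2--handles.  The linking matrix of the zero-framed link
  $\Lambda$ vanishes, so these disks have intersection number zero with
  all of~$H_2(X_\Lambda^\circ)$.

  By Lemma~\ref{lem:pairs}, there are integers $c_i$ with
  $\phi_x\beta_i=c_i\,\phi_x\alpha_i$.  For $1\le i\le b$, the class
  $a_i'-2c_ia_i\in H_1(G_i)$ is primitive, so it is represented by a
  nonseparating simple closed curve~$v_i$.  The class of $v_i$ in
  $H_{L_n}$ is
  \[
  2\phi_x\beta_i-2c_i\,\phi_x\alpha_i=0.
  \]
  Its self-linking is even, because $v_i\equiv a_i'$ modulo $2$ in
  $H_1(G_i)$ and $a_i'$ has self-linking zero.  By
  Proposition~\ref{prop:compress}, $L_n$ and $L'$ cobound disjoint
  smooth annuli in $Z=(S^3\times[0,1])\#\,b(S^2\times S^2)$ which have
  intersection number zero with all of~$H_2(Z)$.

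  Let $W=X_\Lambda\#\,b(S^2\times S^2)$, so that
  $W^\circ=Z\cup_{S^3}X_\Lambda^\circ$.  Gluing the annuli to the disks
  gives disjoint smooth disks for $L_n$ in $W^\circ$.  They pair
  trivially with $H_2(W^\circ)=H_2(Z)\oplus H_2(X_\Lambda^\circ)$.
  Since $W$ is simply connected, the intersection pairing identifies
  $H_2(W^\circ,\partial W^\circ)$ with $\Hom(H_2(W^\circ),\Z)$.  Hence
  $L_n$ is smoothly H-slice in~$W$.

  (2) Suppose $L_n$ is topologically H-slice in $X_\Lambda\#X$.  By
  Proposition~\ref{prop:obstruction}, some homomorphism
  $\phi\colon V\to H$ satisfies $\phi_*\mu(\Lambda)=\mu(L_n)$.  By
  \eqref{eq:Lambda}, \eqref{eq:Ln} and Proposition~\ref{prop:algebra},
  we have $n\in S$.
\end{proof}

\section{Slice disks in a closed 4--manifold}
\label{sec:closed}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
  Take $S$ recursively enumerable but not recursive, and let $\Lambda$,
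  $L_n$ and $W=X_\Lambda\#\,b(S^2\times S^2)$ be as in
  Section~\ref{sec:links}.  Let $r$ be the number of components of
  $\Lambda$, and put
  \[
  X=W\cup_{M_\Lambda}(-X_\Lambda).
  \]
  The double of a 4--ball with $r$ evenly framed 2--handles attached is
  $r(S^2\times S^2)$ \cite[Section~5.1]{GS}.  Thus $X$ is diffeomorphic
  to $(r+b)(S^2\times S^2)$.  Let $e_1,\ldots,e_r\in H_2(X)$ be the
  classes of the 2--handles of~$-X_\Lambda$.  Since the intersection
  form of $X_\Lambda$ vanishes, $H_2(M_\Lambda)\to H_2(X_\Lambda)$ is
  onto.  So the $e_i$ span the image of $H_2(\partial W)$ in $H_2(X)$,
  and $e_i\cdot e_j=0$ for all $i$ and~$j$.

  Outside the 0--handle of $-X_\Lambda$, the cores of its 2--handles are
  disjoint disks in the classes~$e_i$.  Their boundary $\Lambda'$ is
  $\Lambda$ up to mirroring and reversal of all orientations, so
  $\mu(\Lambda')=\pm\mu(\Lambda)$.  We claim that the split union
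  $\Lambda'\sqcup L_n$ bounds disks as in the theorem, in either
  category, if and only if $n\in S$.

  Suppose $n\in S$.  The disks for $L_n$ given by
  Theorem~\ref{thm:precise}(1) are disjoint from these cores.  They
  vanish in $H_2(W^\circ,\partial W^\circ)$, so their classes in
  $H_2(X)$ come from $H_2(\partial W)$ and lie in the span of the~$e_i$.
  Join the ball removed from $W$ to the 0--handle of $-X_\Lambda$ along
  an arc missing all the disks.  The complement of the resulting ball
  contains the required smooth disks for $\Lambda'\sqcup L_n$.

  Conversely, suppose such locally flat disks exist, and let $Y$ be
  their exterior.  Their classes have square zero, so
  $\partial Y=M_{\Lambda'\sqcup L_n}$.  Write the class of the $j$th
  disk for $L_n$ as $\sum_i c_{ij}e_i$.  Denote the meridians of
  $\Lambda'$ by $m_i'$ and those of $L_n$ by $m_j$, and define
  $\phi\colon V\to H$ by $\phi(m_i')=-\sum_j c_{ij}m_j$.  By
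  Lemma~\ref{lem:extend}, for each $u\in\Hom(H,\Z)$ the class
  \[
  (u\circ\phi,\,u)\in\Hom(V,\Z)\oplus\Hom(H,\Z)=H^1(\partial Y)
  \]
  extends over~$Y$.  The product of any three such classes vanishes on
  $[\partial Y]$.  By~\eqref{eq:cup},
  $\phi_*\mu(\Lambda')+\mu(L_n)=0$.  After replacing $\phi$ by $-\phi$
  if necessary, Proposition~\ref{prop:algebra} gives $n\in S$.
\end{proof}

\end{document}
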